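\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\X{\mathbb{X}}\def\M{\mathbb{M}}
\def\E{\mathbb{E}}\def\PP{\mathbb{P}}
\def\gen{\mathcal{L}}\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}\def\cM{\mathcal{M}}
\def\act{\mathcal{A}}\def\trap{\mathcal{N}}\def\good{\mathcal{G}}

\title{The non-equilibrium steady state of a Lennard-Jones fluid between two heat reservoirs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ Lennard-Jones particles in a channel with periodic cross-section. They obey Newton's equations in the middle of the channel and meet Langevin reservoirs only at its two ends. For every $N\ge2$, every density and every pair of temperatures, we prove that there is exactly one absolutely continuous stationary state. It is dominated by a multiple of a Gibbs measure, it attracts in total variation every initial condition that ever reaches a reservoir, and it carries heat from the hot end to the cold end.

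The system has no Lyapunov function in the usual sense. We divide phase space into a good set, where control and hypoellipticity are available, and bad sets, where they fail. A bad set may take arbitrarily long to leave, but the contact with the reservoirs during the stay can be bounded, and this is enough.
\end{abstract}

\section{Introduction}

A derivation of Fourier's law from mechanics begins with a stationary state. A system placed between two reservoirs is expected to settle into a distribution that carries heat from one to the other. Whether this distribution exists is already a serious question, discussed for both crystals and fluids in the survey \cite{BLR}. This paper answers it for a basic model of a fluid: Lennard-Jones particles in a channel, thermostatted in two end regions, as in molecular dynamics computations of thermal conductivity.

Let $q_i$ and $p_i$ be the position and momentum of particle $i$, and let $x_i$ be its coordinate along the channel. The equations of motion are
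\begin{equation}\label{eq:sde}
dq_i=p_i\,dt,\qquad dp_i=-\nabla_{q_i}H\,dt-\gamma(x_i)p_i\,dt+\sqrt{2\gamma(x_i)T(x_i)}\,dB_i .
\end{equation}
Here $H$ is the energy and the $B_i$ are independent standard Brownian motions. The friction $\gamma$ vanishes on a slab $|x|\le\ell$, which we call the \emph{bulk}. The temperature $T$ equals $T_-$ to the left of the bulk and $T_+$ to its right.

\bigskip

If $T_-=T_+$, the Gibbs measure is stationary. Otherwise no formula is available, and existence must be proved by estimates. For crystals this was done in \cite{EPR1,RT,CEHR}, under growth conditions on smooth potentials; see \cite{HM09} for what can go wrong without them. In a crystal the same particles are attached to the reservoirs at all times. Singular interactions are treated in \cite{HeM,LM} and more recently in \cite{DNT,CGP}, but there every particle feels the bath wherever it is. Baths confined to part of space have been studied for linear kinetic equations, which describe a single particle \cite{DHHM}.

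The closest work on fluids is that of Goldstein, Lebowitz and Presutti \cite{GLP} and of Goldstein, Kipnis and Ianiro \cite{GKI}. The latter prove existence, uniqueness and convergence for particles with a long-range repulsive interaction in a cavity whose whole surface is a thermal wall. To our knowledge, existence at unequal temperatures has remained open for a Lennard-Jones fluid driven only at its boundary.

There are two obstacles. First, a fast particle moving across the channel need not approach a reservoir, so high energy need not be dissipated. Second, attracting particles form droplets, which can drift through the bulk arbitrarily slowly. Both occur in extreme form when all particles lie and move in the plane $x=0$. Such states have arbitrarily large energy and never feel the reservoirs. Hence no nonnegative function has drift at most $-1$ outside a compact set.

\bigskip

Our starting point is the idea of Mattingly, McKinley and Pillai \cite{MMP}, who studied a bead-spring pair with a Lennard-Jones singularity. They apply control theory and H\"ormander's theorem on a good set, and ask only for an exit estimate on the remaining bad set. Two changes are needed here.

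One of our bad sets cannot be left in bounded time. We therefore measure a stay in it by the accumulated friction $\int\sum_i\gamma(x_i)\,dt$. This quantity bounds both the energy that the reservoirs supply and the contraction of phase volume.

Our good set, in turn, is not compact. We control only the particles that are already in a reservoir, and use the tail of the potential to pull the others in, however much energy they have. We also use a quantitative form of H\"ormander's theorem, with constants that grow subexponentially in the energy.

Several other ingredients are borrowed. Deducing a drift for $e^{\theta H}$ from dissipation along trajectories follows \cite{RT}. The virial function in Fact \ref{f:virial} is a localized version of one in \cite{LM}. Bounding a stationary density by local hypoelliptic estimates and a maximum principle is in the spirit of \cite{BL}. Uniqueness is obtained by comparison with an equilibrium process, as in \cite{Hai,CEHR}, and the sign of the heat current by an entropy production argument of the type in \cite{EPR2,MNV}.

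\subsection{Plan of the paper and summary of results}

The model is defined next. The main result is Theorem \ref{t:main}. Section \ref{s:cond} reduces existence and convergence to a bracket condition and an upper bound on time averages. Section \ref{s:bad} contains the exit estimates and the control argument. Section \ref{s:horm} verifies the two conditions, and Section \ref{s:heat} treats the heat current. Supporting calculations are in the appendices.

We do not obtain a rate of convergence. The proof uses the analyticity and the tail of the potential, so it does not cover truncated potentials or hard spheres.

\subsection{Definition of the model}

Fix $d\ge2$, $N\ge2$, $L>0$, $0<\ell<\ell'$ and $0<T_-\le T_+$. Positions lie in the cylinder $\M=\R\times(\R/L\Z)^{d-1}$. We write $x_i$ and $v_i$ for the first components of $q_i$ and $p_i$, and $r_{ij}$ for the distance from $q_i$ to $q_j$. The phase space $\X$ consists of the points $z=(q,p)\in\M^N\times\R^{dN}$ with all $r_{ij}>0$. The energy is
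\[
H=C_H+\sum_i\Big(\tfrac12|p_i|^2+W(x_i)\Big)+\sum_{i<j}\Phi(q_i-q_j).
\]

\begin{assumption}\label{a:main}
We have $T(x)=T_\pm$ for $\pm x>0$, and the following conditions hold.
\begin{enumerate}
\item \emph{Reservoirs.} The function $\sqrt\gamma$ is smooth and bounded, with bounded derivatives of all orders. It is even, nondecreasing on $[0,\infty)$, and vanishes exactly on $[-\ell,\ell]$.
\item \emph{Walls.} The function $W\ge0$ is smooth and vanishes on $[-\ell',\ell']$. Near each of $\pm\infty$ it is a polynomial of degree at least two.
\item \emph{Repulsive core.} The potential $\Phi$ is even and real analytic on $\M\setminus\{0\}$. Near $0$ it equals $|q|^{-2\nu}\psi(q)$, where $\nu\ge1$ is an integer, $\psi$ is analytic and $\psi(0)>0$.
\item \emph{Tail.} The potential $\Phi$ and each of its derivatives tend to zero as $|x|\to\infty$. There is an $R_0>0$ such that $\partial_x\Phi\ne0$ for $|x|\ge R_0$.
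\end{enumerate}
\end{assumption}

\begin{remark}
For $d=2,3$ the assumption holds for the periodic Lennard-Jones potential
\[
\Phi(q)=\sum_{n\in\{0\}\times L\Z^{d-1}}\phi(|q+n|),\qquad \phi(r)=r^{-12}-r^{-6}.
\]
Indeed, the series converges uniformly in a complex neighborhood of each $q\neq0$, and also near $0$ once the term $n=0$ is removed. Decay follows by dominated convergence. Finally $\partial_x\Phi=x\sum_n\phi'(|q+n|)/|q+n|$, and $\phi'(r)>0$ for $r>2^{1/6}$. No relation between $N$, $L$, $\ell$ and the temperatures is assumed.
\end{remark}

We choose $C_H$ so that $H\ge1+\frac12|p|^2+\sum_iW(x_i)$. The letter $C$ denotes a constant that may change from line to line. The sublevel sets of $H$ are compact in $\X$. The quantities $|x_i|$, $|p_i|$, $1/r_{ij}$ and each derivative of $H$ are bounded by $CH^C$.

\section{Ergodicity}

Let $Z_t$ solve \eqref{eq:sde}, and let $\cP_t$ be its transition kernel. Put $m(z)=\max_i|x_i|$. The \emph{active set} $\act=\{m>\ell\}$ consists of the states with a particle in a reservoir. The \emph{trapped set} $\trap$ consists of the states whose forward Hamiltonian orbit never enters $\act$. Along such an orbit $\sum_ix_i$ is bounded and has the constant derivative $\sum_iv_i$. Thus $\trap\subset\{\sum_iv_i=0\}$, and $\trap$ is a Lebesgue null set. The process started in $\trap$ stays there.

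\begin{theorem}\label{t:main}
Under Assumption \ref{a:main} the following statements hold.
\begin{enumerate}
\item There is a stationary probability measure $\pi=f\,dz$. Its density is smooth on $\act$, and $0<f\le Ce^{-\theta H}$ almost everywhere, for some $C,\theta>0$.
\item For every $z\notin\trap$ we have $\|\cP_t(z,\cdot)-\pi\|_{TV}\to0$ as $t\to\infty$. In particular, $\pi$ is the only stationary probability measure that gives no mass to $\trap$.
\item If $T_-<T_+$, the mean power supplied by the hot reservoir is strictly positive:
\[
J:=\int\sum_{i:\,x_i>0}\gamma(x_i)\big(d\,T_+-|p_i|^2\big)\,\pi(dz)>0 .
\]
\end{enumerate}
\end{theorem}

Convergence will come from the following Harris-type theorem of Pich\'or and Rudnicki \cite{PR}.

\begin{theorem}\label{t:PR}
Let $(U_t)$ be a strongly continuous semigroup on $L^1$ of a $\sigma$-finite measure space that maps probability densities to probability densities. Suppose that some $U_t$ dominates a nonzero integral operator with nonnegative kernel. Suppose also that there is exactly one invariant density $f$, and that $f>0$ almost everywhere. Then $U_tg\to f$ in $L^1$ for every density $g$.
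\end{theorem}

We abbreviate $\gamma_i=\gamma(x_i)$, $T_i=T(x_i)$ and $\sigma_i=\sqrt{2\gamma_iT_i}$, and set
\[
\Gamma=\sum_i\gamma_i,\qquad \Xi=\sum_i\gamma_i|p_i|^2,\qquad D_t=\int_0^t\Xi(Z_s)\,ds .
\]
Thus $D_t$ is the energy removed by friction, and
\begin{equation}\label{eq:energy}
dH=\Big(d\sum_i\gamma_iT_i-\Xi\Big)dt+\sum_i\sigma_ip_i\cdot dB_i .
\end{equation}

We also need processes with the same noise and a different friction. Let $\beta(x)\in[-1,1]$ be constant on each of the two half-lines, and let $X_H$ be the Hamiltonian vector field. Put $\beta_i=\beta(x_i)$ and
\[
\gen_\beta=X_H+\sum_i\gamma_i\big(T_i\Delta_{p_i}-\beta_i\,p_i\cdot\nabla_{p_i}\big),\qquad \cQ(u)=\sum_i\gamma_iT_i|\nabla_{p_i}u|^2 .
\]
Then $\gen_\beta e^u=e^u(\gen_\beta u+\cQ(u))$, and \eqref{eq:sde} has generator $\gen=\gen_1$. Since $\gen_\beta H\le CH$, none of these processes explodes. By Girsanov's theorem their laws are equivalent on bounded time intervals. We write $\E^\beta_z$ for the corresponding expectations, and put $\theta_0=\min\{\frac12,\frac1{4T_+}\}$ and $I(q,p)=(q,-p)$.

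\begin{fact}[Time reversal]\label{f:dual}
Let $0\le\theta\le\theta_0$ and $0\le\beta\le1$. Set $\beta'=2\theta T-\beta$ and
\[
M_t=\exp\int_0^tc(Z_s)\,ds,\qquad c=\sum_i\gamma_i(\beta_i-\theta T_i)(d-\theta|p_i|^2).
\]
Then for all Borel functions $g,h\ge0$,
\[
\int h(Iz)\,\E^\beta_z[g(Z_t)]\,e^{-\theta H}dz=\int g(Iz)\,\E^{\beta'}_z[M_th(Z_t)]\,e^{-\theta H}dz .
\]
In particular, $e^{-\theta H}dz$ is invariant when $\beta=\theta T$.
\end{fact}

Fix a probability measure $\mu_0=f_0\,dz$, with $f_0$ smooth and compactly supported in $\{m<\ell\}$. We will obtain $\pi$ as a limit of the time averages
\[
\mu_\lambda=\lambda\int_0^\infty e^{-\lambda t}\mu_0\cP_t\,dt,\qquad 0<\lambda\le1 .
\]
The next lemma takes the place of a Lyapunov function. Because of the factor $\Gamma$, it says nothing about the mass outside $\act$.

\begin{lemma}[Lyapunov estimate]\label{l:lyap}
There is a $\theta_1\in(0,\theta_0]$ such that $\sup_\lambda\int\Gamma e^{\theta_1H}d\mu_\lambda<\infty$.
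\end{lemma}

Fact \ref{f:dual} and Lemma \ref{l:lyap} are proved in Appendix \ref{s:appA}. The lemma rests on the results of Section \ref{s:bad}.

\subsection{Conditions for convergence to a steady state}\label{s:cond}

\begin{prop}\label{p:cond}
Parts (i) and (ii) of Theorem \ref{t:main} follow from the two conditions below.
\begin{enumerate}
\item \emph{Bracket Condition:} Every $\gen_\beta$ satisfies the parabolic H\"ormander condition on $\act$.
\item \emph{Domination Condition:} There are $C$ and $\theta\in(0,\theta_0]$ such that $\mu_\lambda\le Ce^{-\theta H}dz$ for all $\lambda\in(0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
By Fact \ref{f:dual}, $\cP_t$ maps densities to densities. For a continuous compactly supported density, the formula there gives pointwise convergence as $t\to0$, and Scheff\'e's lemma gives convergence in $L^1$. So $\cP_t$ induces a strongly continuous semigroup on $L^1(dz)$.

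By domination, the densities of $\mu_\lambda$ converge weakly in $L^1$ along a sequence $\lambda\to0$. The limit $f\le Ce^{-\theta H}$ is a probability density. It is invariant because $\|\mu_\lambda\cP_t-\mu_\lambda\|_{TV}\le2\lambda t$. By H\"ormander's theorem it is smooth on $\act$.

We next show that every invariant density is positive almost everywhere. Let $F$ be the set where it is positive. For almost every $z\in F$ we have $\cP_t(z,F)=1$. The same then holds for the process with $\beta=\theta T$, which preserves the finite measure $e^{-\theta H}dz$. Consequently this process preserves both $1_Fe^{-\theta H}dz$ and $1_{F^c}e^{-\theta H}dz$. By hypoellipticity, $1_F$ agrees almost everywhere on $\act$ with a smooth function.

The set $\act$ is connected, since $N\ge2$ and collisions have codimension $d\ge2$. Hence one of these two invariant measures gives no mass to $\act$. A process started from that measure avoids the open set $\act$ at all rational times, and so at all times. The measure is therefore carried by the null set $\trap$, and it vanishes. Thus $F^c$ is null.

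If $f'\ne f$ were another invariant density, then $(f-f')_+$ would be invariant and nonzero, and would vanish on a set of positive measure. So $f$ is unique.

Finally let $z\notin\trap$, and choose $t$ so that the Hamiltonian orbit of $z$ enters $\act$ before time $t$. The process follows that orbit as long as it stays outside $\act$. Hence almost surely $Z_s\in\act$ for some rational $s\in(0,t)$. By the Bracket Condition, the restriction of $\cP_s(z,\cdot)$ to $\act$ is absolutely continuous, and $\cP_{t-s}$ preserves this property. Summing over $s$ shows that $\cP_t(z,\cdot)$ is absolutely continuous.

In particular $\cP_1(z,\cdot)$ has a density for all $z\in\act$, which supplies the kernel required in Theorem \ref{t:PR}. Applying that theorem to the density of $\cP_t(z,\cdot)$ finishes the proof.
\end{proof}

\subsection{Bad sets and control}\label{s:bad}

For a small $\eta$ and a large $R$, both fixed in Section \ref{s:horm}, the good set is
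\begin{equation}\label{eq:good}
\good=\{\ell+\eta\le m\le R\}.
\end{equation}
Its complement consists of two bad sets. In $\{m<\ell+\eta\}$ the noise is weak or absent. In $\{m>R\}$ the particles that feel the noise may be too far away to pass it on to the others.

\subsubsection{Two escape lemmas}

In the first bad set, even a little noise moves the total momentum away from zero, and the center of mass then drifts towards a reservoir. The following lemma expresses this without any reference to elapsed time.

\begin{lemma}[Escape from the bulk]\label{l:bulk}
For each $\kappa\in(0,1)$ there are $\eta\in(0,\ell'-\ell)$ and a smooth function $u$ such that, on $\{m\le\ell+\eta\}$ and for every $\beta$,
\[
|u|\le1,\qquad \gen_\beta u+\cQ(u)\le-\kappa^{-1}\Gamma+\kappa\,\Xi .
\]
\end{lemma}

\begin{proof}
Let $X=\sum_ix_i$, $V=\sum_iv_i$ and $\zeta(s)=s^2/(1+s^2)$. Note that $\zeta''\ge1$ on $[-\frac14,\frac14]$. For $\epsilon\in(0,1)$ put
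\[
u=-\epsilon\,\zeta(V/\epsilon)-\epsilon^2X\tanh(V/\epsilon).
\]
On $\{m\le\ell'\}$ we have $|X|\le N\ell'$, and so, uniformly in $\epsilon$,
\[
|u|\le C\epsilon,\qquad|\partial_Vu|\le C,\qquad\partial_V^2u\le-\epsilon^{-1}\zeta''(V/\epsilon)+C .
\]
There $X_HV=0$, because the walls exert no force and the pair forces cancel. The friction term and $\cQ(u)$ together are at most $C\sum_i\gamma_i|p_i|+C\Gamma\le\kappa\Xi+C_\kappa\Gamma$. Therefore, after enlarging $C_\kappa$,
\[
\gen_\beta u+\cQ(u)\le-\epsilon^2V\tanh(V/\epsilon)-\epsilon^{-1}\zeta''(V/\epsilon)\sum_i\gamma_iT_i+C_\kappa\Gamma+\kappa\Xi .
\]
Fix $\epsilon$ so that $|u|\le1$ and $T_-/\epsilon\ge C_\kappa+\kappa^{-1}$. This proves the claim where $|V|\le\epsilon/4$.

Where $|V|>\epsilon/4$, the first term on the right is at most $-\frac14\epsilon^3\tanh\frac14$. The next two are bounded by a fixed multiple of $\Gamma$, and $\Gamma\le N\gamma(\ell+\eta)$. The claim follows for small $\eta$.
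\end{proof}

We will use the following consequence of the Cauchy--Schwarz inequality. For $a>0$, the distance that a particle covers inside $\{|x|\ge\ell+a\}$ during $[0,t]$ is at most
\begin{equation}\label{eq:travel}
\big(tD_t/\gamma(\ell+a)\big)^{1/2}.
\end{equation}

\begin{lemma}[Escape from the walls]\label{l:wall}
Fix $\beta$. If $m(z_n)\to\infty$, then $D_1\to\infty$ in probability for the process with generator $\gen_\beta$ started at $z_n$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, some event $\{D_1\le K\}$ has probability bounded below. By symmetry and a further extraction, we may assume that $x_i(z_n)\to+\infty$ for $i$ in a nonempty set $S$, while the other $x_j(z_n)$ are bounded above. By \eqref{eq:travel}, both properties hold uniformly on $[0,1]$ on this event.

Consider $V_S=\sum_{i\in S}v_i$. On the event, $\int_0^1V_S^2\,dt\le C$, so $|V_S|\le C$ at some time in $[0,\frac13]$ and at some time in $[\frac23,1]$. Between these times the forces within $S$ cancel. The other particles and the friction change $V_S$ by a bounded amount, and the wall changes it by an amount tending to $-\infty$. The oscillation of the martingale part of $V_S$ must therefore tend to infinity on the event. This is impossible, since its quadratic variation is bounded.
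\end{proof}

\subsubsection{Dissipation via control}

Call a sequence $(z_n)$ in $\X$ \emph{quiet} if $H(z_n)\to\infty$ and, for each $t$, the laws of $D_t$ under $\PP_{z_n}$ are tight. Say that it \emph{holds} a set $S$ of particles if $\inf_n|x_i(z_n)|>\ell$ for every $i\in S$. The next proposition says that one particle in a reservoir is enough to reach the energy stored in all the others.

\begin{prop}\label{p:quiet}
No quiet sequence holds a nonempty set of particles.
\end{prop}

The proof uses three facts, which are proved in Appendix \ref{s:appB}. We write $q_S$ and $p_S$ for the coordinates of the particles in $S$.

\begin{fact}[Restarting]\label{f:restart}
Let $(z_n)$ be quiet, let $F\subset\X$ be closed, and let $\tau_F$ be its hitting time. If $\limsup_n\PP_{z_n}(\tau_F\le t)>0$ for some $t$, then $F$ contains a quiet sequence.
\end{fact}

\begin{fact}[Repulsion]\label{f:virial}
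Given $S$ and $a,K>0$, there is a smooth function $\Psi$ on $\X$ with $|\Psi|\le C|p_S|$ and $|\nabla_p\Psi|\le C$, such that
\[
\gen\Psi\ge\sum_{i<j\text{ in }S}r_{ij}^{-1}-C(1+|p_S|^2)
\]
whenever the particles of $S$ lie in $\{|x|\le K\}$ and are at distance at least $a$ from all other particles.
\end{fact}

\begin{fact}[Tubes]\label{f:tube}
Given a dimension, $K,t>0$ and $\delta\in(0,1)$, there are $\delta_0,\alpha>0$ with the following property. Let $\xi$ be a continuous adapted process with $|\xi_0|\le\delta_0$, and let $\tau$ be a stopping time. Suppose that $d\xi=b\,ds+A\,dB$, with $|b|,\|A\|,\|A^{-1}\|\le K$, until time $t\wedge\tau$ or until $|\xi|$ reaches $\delta$, whichever comes first. Then $\PP(\sup_{s\le t\wedge\tau}|\xi_s|<\delta)\ge\alpha$.
\end{fact}

\begin{proof}[Proof of Proposition \ref{p:quiet}]
Suppose the contrary, and choose a quiet sequence $(z_n)$ holding a set $S$ of the largest possible size. By Fact \ref{f:restart} and maximality, the following holds along every quiet sequence and for all $a,b,t>0$:
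\begin{equation}\label{eq:max}
\PP_{z_n}\Big(\exists\,s\le t,\ \exists\,j\notin S:\ \min_{i\in S}|x_i(s)|\ge\ell+a,\ |x_j(s)|\ge\ell+b\Big)\longrightarrow0 .
\end{equation}

\emph{Step 1: the particles of $S$ may be given bounded energy.}
Choose $a\in(0,\ell'-\ell)$ with $|x_i(z_n)|\ge\ell+3a$ for all $n$ and all $i\in S$. By Lemma \ref{l:wall}, $m(z_n)$ is bounded. By tightness, \eqref{eq:travel} and \eqref{eq:max}, there is a $t_0>0$ such that, with probability at least $\frac12$ for large $n$, the following holds on $[0,t_0]$:
\[
\ell+2a\le|x_i|\le C\ \ (i\in S),\qquad |x_j|\le\ell+a\ \ (j\notin S),\qquad\int_0^{t_0}|p_S|^2ds\le C.
\]
The martingale part of $\Psi(Z_s)$ has bounded quadratic variation. After discarding an event of probability $\frac14$, it is bounded by $C$ on $[0,t_0]$.

On the remaining event, pick times $s_1\le t_0/3$ and $s_2\in[2t_0/3,t_0]$ at which $|p_S|\le C$. It\^o's formula and Fact \ref{f:virial} give
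\[
\int_{s_1}^{s_2}\Big(|p_S|^2+\sum_{i<j\text{ in }S}r_{ij}^{-1}\Big)ds\le C .
\]
So $(q_S,p_S)$ visits a fixed compact set of collision-free states with $|x_i|\ge\ell+2a$. By Fact \ref{f:restart}, we may replace $(z_n)$ by a quiet sequence along which $(q_S,p_S)$ converges to a point of that set. Since $H(z_n)\to\infty$, some particle lies outside $S$.

\emph{Step 2: the control.}
Place one particle of $S$ at $|x|=\ell+2a+R_0$. By Assumption \ref{a:main}(iv), the $x$-component of the force it exerts has a fixed sign on the compact slab $\{|x|\le\ell+a\}$ and is bounded away from zero there. Place the other particles of $S$ so far away that the same is true of the total force exerted by $S$. Each particle is placed on the side of the bulk where it started.

Since $d\ge2$, there is a smooth collision-free path $\bar q(s)$ for the particles of $S$, lying in $\{|x|>\ell+3a/2\}$, which starts with the limiting positions and momenta and rests in this configuration for $s\ge1$. Choose $\epsilon\in(0,1)$ and $F_0>0$ so that $|q_S-\bar q(s)|\le\epsilon$ has two consequences. First, the particles of $S$ are uniformly separated and lie in $\{|x|\ge\ell+3a/2\}$. Second, if $s\ge1$, the $x$-component of their force on the slab keeps its sign and has modulus at least $F_0$. Fix $t$ such that
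\begin{equation}\label{eq:t}
t(F_0t-2)>4N\ell',
\end{equation}
and put $t_*=1+2t$.

Let $\tau$ be the first time at which $|x_j|\ge\ell+a$ for some $j\notin S$. Apply Fact \ref{f:tube} to $\xi=p_S-\dot{\bar q}$ on $[0,t_*]$, with $\delta=\epsilon/(2t_*)$. For large $n$ we have $|q_S-\bar q|\le\epsilon$ until $|\xi|$ reaches $\delta$. Before $\tau$, the other particles are then at distance at least $a/2$ from $S$. So the hypotheses hold with a constant independent of $n$. For large $n$ the event
\[
\Omega_n=\{|q_S(s)-\bar q(s)|\le\epsilon\text{ for all }s\le t_*\wedge\tau\}
\]
therefore has probability at least some $\alpha>0$.

\emph{Step 3: the other particles are pulled out of the bulk.}
Let $X'=\sum_{j\notin S}x_j$ and $V'=\sum_{j\notin S}v_j$, and let $b\in(0,a)$. By \eqref{eq:max}, outside a subset of $\Omega_n$ of vanishing probability, all particles $j\notin S$ remain in $\{|x|<\ell+b\}$ up to time $t_*$.

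While they do, the friction changes $V'$ by at most $(N\gamma(\ell+b)t_*D_{t_*})^{1/2}$. The noise in $V'$ has quadratic variation at most $2NT_+\gamma(\ell+b)t_*$. Since $D_{t_*}$ is tight, we can choose $b$ so small that, for large $n$, on a subset of $\Omega_n$ of probability at least $\alpha/2$, these particles stay in $\{|x|<\ell+b\}$ and the two contributions add up to at most $1$ in modulus throughout $[0,t_*]$.

The only other contribution to $V'$ is the force exerted by $S$. On this subset,
\[
|X'(1+2t)-2X'(1+t)+X'(1)|=\Big|\int_1^{1+t}\big(V'(s+t)-V'(s)\big)ds\Big|\ge t(F_0t-2).
\]
The left side is at most $4N\ell'$, which contradicts \eqref{eq:t}.
\end{proof}

\subsection{Density bounds via H\"ormander's condition}\label{s:horm}

One particle in a reservoir passes noise to all the others, because it feels each of them through a different singularity. Fix a particle $k$. For a multi-index $\alpha$ put
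\[
F_\alpha(q)=\big(\partial^\alpha\nabla\Phi(q_k-q_j)\big)_{j\ne k}\in\R^{d(N-1)} .
\]

\begin{lemma}\label{l:gram}
For each $R$ there are $n_0$ and $C$ such that, on $\{m\le R\}$, the smallest eigenvalue of $G=\sum_{1\le|\alpha|\le n_0}F_\alpha F_\alpha^{\mathsf T}$ is at least $C^{-1}H^{-C}$.
\end{lemma}

\begin{proof}
Suppose that $(a_j)_{j\ne k}$ is orthogonal to all $F_\alpha$ with $|\alpha|\ge1$, at a collision-free configuration. Then the analytic function $y\mapsto\sum_{j\ne k}a_j\cdot\nabla\Phi(y-q_j)$ is constant near $q_k$. It is therefore constant on the connected set $\M\setminus\{q_j:j\ne k\}$. If $a_j\ne0$, it is unbounded as $y\to q_j$ in the direction $a_j$. Hence all $a_j$ vanish, and the $F_\alpha$ span $\R^{d(N-1)}$.

Now take any configuration $\bar q\in\M^N$, with collisions allowed, and a small closed cube $Q$ around it. Let $\Theta$ be the product of $r_{ij}^2$ over the pairs that coincide at $\bar q$. It is analytic near $Q$, it is at most $1$, and its zeros in $Q$ are exactly the collisions.

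Each maximal minor of the family $(F_\alpha)_{|\alpha|\ge1}$ becomes analytic near $Q$ after multiplication by a power of $\Theta$. By the first paragraph, the common zeros in $Q$ of the resulting functions lie in $\{\Theta=0\}$. The ring of functions analytic near a closed cube is Noetherian \cite{Fr}, so finitely many of them have the same common zeros in $Q$. Let $g$ be the sum of their squares.

The \L ojasiewicz inequality \cite[Theorem 6.4]{BM} states that if $g$ and $\Theta$ are analytic near $Q$, and $\Theta$ vanishes wherever $g$ does in $Q$, then $|g|\ge C^{-1}|\Theta|^C$ on $Q$. By the Cauchy--Binet formula, $\det G\ge g\ge C^{-1}H^{-C}$ over $Q$ once $n_0$ is large. Since $\|G\|\le CH^C$, the eigenvalue bound holds over $Q$. Finitely many such cubes cover the configurations with $m\le R$.
\end{proof}

Write $\gen_\beta=X_0+\frac12\sum_{i,a}X_{ia}^2$, where $X_{ia}=\sigma_i\partial_{p_i^a}$ and $X_0=X_H-\sum_i\beta_i\gamma_i\,p_i\cdot\nabla_{p_i}$.

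\begin{lemma}[Bracket Condition]\label{l:bracket}
At every point, the fields $\partial_{p_k^a}$, $1\le a\le d$, and their iterated brackets with each other and with $X_0$ span the tangent space. In particular, the Bracket Condition holds.
\end{lemma}

\begin{proof}
For every $j$, and for $|\alpha|\ge1$,
\begin{align}
[\partial_{p_j^a},X_0]&=\partial_{q_j^a}-\beta_j\gamma_j\partial_{p_j^a},\label{eq:br1}\\
(\operatorname{ad}\partial_{q_k})^\alpha X_0&=F_\alpha\cdot(\nabla_{p_j})_{j\ne k}+\text{multiples of the }\partial_{p_k^a}.\label{eq:br2}
\end{align}
The first identity yields the $\partial_{q_k^a}$. The second, with Lemma \ref{l:gram}, yields all $\partial_{p_j^a}$. The first then yields all $\partial_{q_j^a}$. At each point of $\act$ some $\sigma_k$ is nonzero, which gives the last assertion.
\end{proof}

To follow the constants at high energy we use an estimate of Kusuoka and Stroock \cite[Corollary 3.25]{KS}; see also \cite{BT}.

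\begin{theorem}\label{t:KS}
Let $Y_0,\dots,Y_r$ be vector fields on $\R^n$ that are bounded together with all their derivatives. Fix a finite family $\mathcal Y$ of iterated brackets $[Y_{j_l},[\dots,[Y_{j_1},Y_i]]]$ with $i\ge1$ and $l\ge0$, and put
\[
\mathcal V(z)=1\wedge\inf_{|\xi|=1}\sum_{Y\in\mathcal Y}(Y(z)\cdot\xi)^2 .
\]
For $z$ in $\{\mathcal V>0\}$, the diffusion generated by $Y_0+\frac12\sum_{i\ge1}Y_i^2$ has a smooth transition density $\rho_t(z,z')$. There is a $C$ such that, for all such $z$, all $z'$ and all $t\le1$,
\[
\rho_t(z,z')+|\nabla_z\rho_t(z,z')|\le\frac{C(1+|z|)^C}{(t\,\mathcal V(z))^{C}}\exp\Big(-\frac{(|z-z'|\wedge1)^2}{Ct(1+|z|)^2}\Big).
\]
\end{theorem}

From now on $\theta=\theta_1/2$, with $\theta_1$ from Lemma \ref{l:lyap}.

\begin{lemma}[Domination on the good set]\label{l:local}
For any $\eta>0$ and $R>\ell+\eta$ there is a $C$ such that, for all $\lambda$, we have $\mu_\lambda\le Ce^{-\theta H}dz$ on an open neighborhood of $\good$.
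\end{lemma}

\begin{proof}
\emph{Step 1: a time change.}
Take $\beta=1$ and $w=e^{-\sqrt H/2}$. Then $w^2\gen=Y_0+\frac12\sum_{i,a}Y_{ia}^2$, where
\[
Y_{ia}=wX_{ia},\qquad Y_0=w^2X_0-\tfrac12\sum_{i,a}(X_{ia}w)Y_{ia}.
\]
Every derivative of these fields is bounded by $CH^Cw$. Extended by zero across the collisions and lifted to $\R^{2dN}$, they satisfy the hypothesis of Theorem \ref{t:KS}. We claim that, for a suitable family $\mathcal Y$,
\begin{equation}\label{eq:V}
\mathcal V\ge e^{-C\sqrt H}\quad\text{on each set}\quad\mathcal U_k=\{|x_k|>\ell+\eta/2,\ m<R+1\}.
\end{equation}

Call a smooth function on $\mathcal U_k$ \emph{tame} if it and each of its derivatives is bounded by $e^{C\sqrt H}$, with $C$ depending on the derivative. Let $\cM$ be the set of finite combinations, with tame coefficients, of the iterated brackets in Theorem \ref{t:KS}. It is closed under brackets and under bracketing with $Y_0$, hence also under bracketing with $w^2X_0$. It contains $\partial_{p_k^a}$, because $1/(w\sigma_k)$ is tame.

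Let $\omega=-1/(2\sqrt H)$, and let $\omega'$ be its derivative with respect to $H$. Bracketing $\partial_{p_k^a}$ with $w^2X_0$ and using \eqref{eq:br1} gives
\[
\partial_{q_k^a}+\omega p_k^aX_0\in\cM .
\]
Bracket this field with $\partial_{p_k^b}$, and use the same relation to eliminate $\partial_{q_k^b}$. The result is
\[
A_{ab}X_0\in\cM,\qquad A_{ab}=\omega\delta_{ab}+(\omega'-\omega^2)p_k^ap_k^b .
\]
Since $d\ge2$, the matrix $A$ has the eigenvalue $\omega$. Thus $\sum_{a,b}A_{ab}^2\ge\omega^2$, so this sum has a tame reciprocal and $X_0\in\cM$.

By Lemma \ref{l:gram}, $G^{-1}$ has tame entries. The proof of Lemma \ref{l:bracket} now shows that every coordinate vector field belongs to $\cM$. The Cauchy--Schwarz inequality gives \eqref{eq:V}.

\emph{Step 2: a mean value inequality.}
Let $z\in\good$ and $E=H(z)$. There is a ball $B$ centered at $z$, of radius $r=C^{-1}E^{-C}$, which lies in some $\mathcal U_k$ and on which $|H-E|\le1$. We identify it with a lift to $\R^{2dN}$ within distance $CE^C$ of the origin.

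Let $\chi\ge0$ be a standard cutoff function for $B$, equal to $1$ on $\frac12B$. Let $g\ge0$ be smooth and supported in $\frac14B$. Denote by $\hat\cP_t$ the semigroup generated by $w^2\gen$, and put $v=\int_0^1\hat\cP_tg\,dt$. Then
\[
\gen(\chi v)=-w^{-2}g+w^{-2}\chi\hat\cP_1g+v\,\gen\chi+2\sum_i\gamma_iT_i\nabla_{p_i}\chi\cdot\nabla_{p_i}v .
\]
The derivatives of $\chi$ are supported at distance at least $r/4$ from the support of $g$. There, the exponential in Theorem \ref{t:KS} absorbs $t^{-C}$ at the price of a power of $E$. By \eqref{eq:V}, the last three terms are therefore bounded by $e^{C\sqrt E}\|g\|_{L^1}1_B$.

Since $\mu_0(B)=0$, we have $\int\gen(\chi v)\,d\mu_\lambda=\lambda\int\chi v\,d\mu_\lambda\ge0$. As $w\le1$, it follows that
\[
\int g\,d\mu_\lambda\le e^{C\sqrt E}\,\mu_\lambda(B)\,\|g\|_{L^1}.
\]
On $B$ we have $\Gamma\ge\gamma(\ell+\eta/2)$, so Lemma \ref{l:lyap} gives $\mu_\lambda(B)\le Ce^{-2\theta E}$. Hence $\mu_\lambda\le Ce^{-\theta H}dz$ on $\frac14B$, with $C$ independent of $z$ and $\lambda$.
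\end{proof}

The escape lemmas, applied to the reversed process, carry this bound across the bad sets.

\begin{lemma}[Domination on $\X$]\label{l:global}
The Domination Condition holds.
\end{lemma}

\begin{proof}
Use Fact \ref{f:dual} with $\beta=1$, and write $\E'$ for $\E^{\beta'}$. The density of $\mu_\lambda$ is $e^{-\theta H}h_\lambda\circ I$, where
\[
h_\lambda(z)=\lambda\int_0^\infty e^{-\lambda t}\,\E'_z[M_th_0(Z_t)]\,dt,\qquad h_0=e^{\theta H}f_0\circ I .
\]
Since $\frac12\le1-\theta T\le1$, the weight $M_t$ has rate
\[
c\le d\,\Gamma-\tfrac\theta2\,\Xi\le C .
\]
Take $\eta$ and $u$ from Lemma \ref{l:bulk} with $\kappa=\min\{1/d,\theta/2\}$. By Lemma \ref{l:wall}, choose $R>\ell'$ so that $\E'_zM_1\le\frac12$ whenever $m(z)>R$. This fixes $\good$. Let $\tau$ be its hitting time. We claim that
\begin{equation}\label{eq:weight}
\sup_{z,t}\E'_zM_{t\wedge\tau}<\infty .
\end{equation}

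Paths are continuous, so before $\tau$ the process stays in the bad set where it started. In $\{m<\ell+\eta\}$ we have $(\gen_{\beta'}+c)e^u\le0$. Thus $M_te^{u(Z_t)}$, stopped at $\tau$, is a supermartingale, and $\E'_zM_{t\wedge\tau}\le e^2$. In $\{m>R\}$ the Markov property gives $\E'_z[M_n;\tau\ge n]\le2^{-n}$ for integers $n\ge0$. Since $M_{t\wedge\tau}\le C\sum_nM_n1_{\tau\ge n}$, this proves \eqref{eq:weight}.

For fixed $t$, the function $\E'_z[M_th_0(Z_t)]$ is continuous in $z$. By Fatou's lemma, $h_\lambda$ is lower semicontinuous. The almost-everywhere bound of Lemma \ref{l:local} therefore gives $h_\lambda\le C$ at every point of $\good$. By the strong Markov property,
\[
h_\lambda(z)\le\|h_0\|_\infty\,\lambda\int_0^\infty e^{-\lambda t}\,\E'_z[M_t;t<\tau]\,dt+C\,\E'_z[M_\tau;\tau<\infty].
\]
By \eqref{eq:weight} and Fatou's lemma, the right side is bounded uniformly in $z$ and $\lambda$.
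\end{proof}

Proposition \ref{p:cond} and Lemmas \ref{l:bracket} and \ref{l:global} prove parts (i) and (ii) of Theorem \ref{t:main}.

\subsection{The heat current}\label{s:heat}

\begin{proof}[Proof of Theorem \ref{t:main}(iii)]
Start the process from $\pi$. Split the right side of \eqref{eq:energy} as $dQ^++dQ^-$, according to the sign of $x_i$. By part (i), $H$ has all moments and $\log f\in L^1(\pi)$. Stationarity gives $\E Q^+_t=Jt=-\E Q_t^-$. The entropy production
\[
\Sigma_t=-\frac{Q_t^+}{T_+}-\frac{Q_t^-}{T_-}+\log f(Z_0)-\log f(Z_t)
\]
therefore has mean $Jt\,(1/T_--1/T_+)$. Moreover,
\[
\frac{Q_t^+}{T_+}+\frac{Q_t^-}{T_-}=d\int_0^t\Gamma\,ds+\sum_i\int_0^t\Big(\frac{\sigma_ip_i}{T_i}\cdot dB_i-\frac{\sigma_i^2|p_i|^2}{2T_i^2}\,ds\Big).
\]
The exponential of the last sum is the Girsanov density that changes $\beta=1$ into $\beta=-1$. Fact \ref{f:dual}, with $\theta=0$ and $g=1$, now gives
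\[
\E e^{-\Sigma_t}=\int\E_z^{-1}\Big[e^{d\int_0^t\Gamma\,ds}f(Z_t)\Big]dz=1 .
\]
By Jensen's inequality $J\ge0$, and $J=0$ forces $\Sigma_t=0$ almost surely for every $t$.

Suppose that $J=0$. Take an open ball $O$ on which $x_1>\ell$, $x_2<-\ell$ and $f>0$. On the event $Z_0\in O$, and until the process leaves $O$, the process $\Sigma_t$ is a continuous semimartingale that vanishes identically. Its martingale part gives $\sigma_i(\nabla_{p_i}\log f+p_i/T_i)=0$ on $O$, for every $i$. Its drift then reduces to $-X_H\log f$, which must vanish as well.

So $\log f+H/T_+$ is annihilated on $O$ by $X_H$ and by the $\partial_{p_1^a}$. By Lemma \ref{l:bracket} with $\beta=0$, it is constant on $O$. This contradicts $\nabla_{p_2}\log f=-p_2/T_-$.
\end{proof}

\appendix

\section{Calculations with the generator}\label{s:appA}

\subsection{Time reversal}

\begin{proof}[Proof of Fact \ref{f:dual}]
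For each $i$,
\begin{align*}
&e^{\theta H}\nabla_{p_i}\cdot\big[(T_i\nabla_{p_i}+\beta_ip_i)(e^{-\theta H}h)\big]\\
&\qquad=T_i\Delta_{p_i}h-\beta_i'\,p_i\cdot\nabla_{p_i}h+(\beta_i-\theta T_i)(d-\theta|p_i|^2)h .
\end{align*}
The field $X_H$ is antisymmetric in $L^2(e^{-\theta H}dz)$ and changes sign under $I$. The formal adjoint of $\gen_\beta$ in this space is therefore $I(\gen_\beta+c)I$.

Let $\chi$ be a smooth, compactly supported function of $H$, equal to $1$ on $\{H\le n+1\}$. Let $\chi_1\ge0$ be a bounded smooth function of $H$ that vanishes exactly on $\{H\le n\}$. The Feynman--Kac semigroups of $\mathcal K=\chi^2\gen_\beta-j\chi_1$ and of its formal adjoint $\mathcal K^*$ preserve $C_c^\infty(\X)$. Differentiating $\langle e^{s\mathcal K^*}h,e^{(t-s)\mathcal K}g\rangle$ in $s$ shows that they are adjoint.

As $j\to\infty$, only paths that stay in $\{H\le n\}$ contribute, and on these the cutoff has no effect. Since neither process explodes, letting $n\to\infty$ gives the identity for $0\le g,h\in C_c^\infty(\X)$. It is an equality of two Radon measures on $\X^2$, so it extends to Borel functions.
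\end{proof}

\subsection{The Lyapunov estimate}

\begin{proof}[Proof of Lemma \ref{l:lyap}]
Apply Lemma \ref{l:bulk} with $\kappa=1/(d\,T_++2)$, and call the results $\eta_0$ and $u_0$. Let $\tau_0$ be the hitting time of $\act_0=\{m\ge\ell+\eta_0\}$. For $0<s\le\theta_0$, outside $\act_0$ we have
\[
\frac{\gen e^{s(H+u_0)}}{e^{s(H+u_0)}}\le s\big(d\,T_+\Gamma-\Xi+2sT_+\Xi+\gen u_0+2s\cQ(u_0)\big)\le-s\Gamma .
\]
Since $|u_0|\le1$ there, It\^o's formula and Fatou's lemma give, for every $z$,
\begin{equation}\label{eq:L1}
\E_z\big[e^{sH(Z_{\tau_0})};\tau_0<\infty\big]+s\,\E_z\int_0^{\tau_0}\Gamma e^{sH}dt\le e^{2s}e^{sH(z)} .
\end{equation}
Put $C_0=dNT_+\sup\gamma$. For $0\le s\le1/(2T_+)$ we have $\gen e^{sH}\le s(C_0-\frac12\Xi)e^{sH}$ everywhere. Hence
\begin{equation}\label{eq:L2}
\E_z\exp\Big(s\big(H(Z_t)-H(z)+\tfrac12D_t-C_0t\big)\Big)\le1 .
\end{equation}

We claim that there is an integer $n$ with the following property. For every $z\in\act_0$ with $H(z)\ge n$, some integer $t\in[1,n]$ satisfies
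\begin{equation}\label{eq:L3}
\E_z[D_t\wedge n]\ge4(C_0t+3).
\end{equation}
Otherwise, choose a counterexample $z_n$ for each $n$. By Markov's inequality $(z_n)$ is quiet. It lies in $\act_0$, so a subsequence holds a particle. This contradicts Proposition \ref{p:quiet}.

Let $t(z)$ be the least $t$ satisfying \eqref{eq:L3}, and set $t(z)=1$ if $H(z)<n$. Take $\theta_1=\min\{\theta_0,1/n\}$. Since $e^{-y}\le1-y/2$ on $[0,1]$, inequality \eqref{eq:L3} gives $\E_ze^{-\theta_1D_t}\le e^{-2\theta_1(C_0t+3)}$ at $t=t(z)$. The Cauchy--Schwarz inequality and \eqref{eq:L2} with $s=2\theta_1$ then yield
\begin{equation}\label{eq:L4}
\E_ze^{\theta_1H(Z_{t(z)})}\le e^{-3\theta_1}e^{\theta_1H(z)},\qquad z\in\act_0,\ H(z)\ge n .
\end{equation}

Start the process from $\mu_0$. Let $\tau_{k+1}$ be the first time at or after $\tau_k+t(Z_{\tau_k})$ at which it lies in $\act_0$, so that $\tau_k\ge k$. Define
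\[
a_k=\E\big[e^{-\lambda\tau_k}e^{\theta_1H(Z_{\tau_k})};\tau_k<\infty\big].
\]
Combine \eqref{eq:L1} with \eqref{eq:L4}, or with \eqref{eq:L2} when $H(Z_{\tau_k})<n$. This gives
\[
a_0\le C,\qquad a_{k+1}\le e^{-\theta_1}a_k+Ce^{-\lambda k},
\]
and so $\sum_ka_k\le C/\lambda$. By \eqref{eq:L1} and \eqref{eq:L2}, the expected integral of $e^{-\lambda t}\Gamma e^{\theta_1H}$ is at most $C$ over $[0,\tau_0)$ and at most $Ca_k$ over $[\tau_k,\tau_{k+1})$. Summing over $k$ and multiplying by $\lambda$ proves the lemma.
\end{proof}

\section{Facts used in the control argument}\label{s:appB}

\begin{proof}[Proof of Fact \ref{f:restart}]
Pass to a subsequence with $\PP_{z_n}(\tau_F\le t)\ge4\alpha>0$, and put $Z'=Z_{\tau_F\wedge t}$. The martingale in \eqref{eq:energy} has quadratic variation at most $2T_+D_t$, so $H(Z')-H(z_n)$ is tight. Choose constants $K_0,K_1,\dots$ such that, for all $n$ and all $k\ge1$,
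\[
\PP_{z_n}\big(H(Z')<H(z_n)-K_0\big)\le\alpha,\qquad\PP_{z_n}(D_{t+k}>K_k)\le4^{-k}\alpha .
\]
By the strong Markov property and Markov's inequality, the event $\{\PP_{Z'}(D_k>K_k)>2^{-k}\}$ has probability at most $2^{-k}\alpha$. All these exceptional events together have probability at most $2\alpha$. There is therefore a point $z_n'\in F$ with $H(z_n')\ge H(z_n)-K_0$ and $\PP_{z_n'}(D_k>K_k)\le2^{-k}$ for every $k\ge1$. The sequence $(z_n')$ is quiet.
\end{proof}

\begin{proof}[Proof of Fact \ref{f:virial}]
Let $\varrho$ be an even, compactly supported function on $\M$, equal to $|q|$ near $0$ and smooth elsewhere. On the covering space $\R^d$, the function $\varrho+C|q|^2$ is convex. Write $q_{ij}=q_i-q_j$ and $p_{ij}=p_i-p_j$, and set
\[
b_i=\sum_{j\in S\setminus\{i\}}\nabla\varrho(q_{ij}),\qquad\Psi=\sum_{i\in S}b_i\cdot p_i .
\]
The $b_i$ are bounded, which gives the bounds on $\Psi$. At the states in question, the walls and the particles outside $S$ exert bounded forces on $S$. With sums over pairs in $S$,
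\[
\gen\Psi\ge\sum_{i<j}p_{ij}\cdot\nabla^2\varrho(q_{ij})p_{ij}-\sum_{i<j}\nabla\Phi(q_{ij})\cdot(b_i-b_j)-C(1+|p_S|).
\]
The first sum is at least $-C|p_S|^2$.

When $r_{ij}$ is small, the pair $(i,j)$ contributes $2r_{ij}$ to $q_{ij}\cdot(b_i-b_j)$. Each third particle $l$ contributes $q_{ij}\cdot(\nabla\varrho(q_{il})-\nabla\varrho(q_{jl}))$, which is at least $-Cr_{ij}^2$ by convexity. Also,
\[
-\nabla\Phi(q)=2\nu\psi(0)|q|^{-2\nu-2}q+O(|q|^{-2\nu})
\]
near $0$. For small $r_{ij}$ we thus have
\[
-\nabla\Phi(q_{ij})\cdot(b_i-b_j)\ge4\nu\psi(0)\,r_{ij}^{-2\nu-1}-Cr_{ij}^{-2\nu}\ge r_{ij}^{-1} .
\]
For all other pairs, both this term and $r_{ij}^{-1}$ are bounded.
\end{proof}

\begin{proof}[Proof of Fact \ref{f:tube}]
Stop all processes at $t\wedge\tau$, or earlier if $|\xi|$ reaches $\delta$. Let $\Lambda\ge1$. By Girsanov's theorem, pass to a measure $\PP'$ under which $\xi$ has the additional drift $-C_1\Lambda\xi$. If $C_1$ is large in terms of $K$ and the dimension, the drift of $e^{\Lambda|\xi|^2}$ under $\PP'$ is at most
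\[
C_1\Lambda\,e^{\Lambda|\xi|^2}(1-\Lambda|\xi|^2)\le C_1\Lambda .
\]
Suppose that $e^{\Lambda\delta_0^2}\le2$. Then the $\PP'$-probability that $|\xi|$ reaches $\delta$ is at most $(2+C_1\Lambda t)e^{-\Lambda\delta^2}$. Choose $\Lambda$ so that this is at most $\frac12$, and then choose $\delta_0$.

The integrand in the Girsanov density is bounded by $C_1\Lambda K$. Hence $\E(d\PP'/d\PP)^2\le e^{(C_1\Lambda K)^2t}$. The Cauchy--Schwarz inequality gives the claim with $\alpha=\frac14e^{-(C_1\Lambda K)^2t}$.
\end{proof}

\begin{thebibliography}{DHHM22}
\bibitem[BL21]{BL} J. Bedrossian and K. Liss. Quantitative spectral gaps for hypoelliptic stochastic differential equations with small noise. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem[BLR00]{BLR} F. Bonetto, J. L. Lebowitz and L. Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}. Imperial College Press, 2000.
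\bibitem[BM88]{BM} E. Bierstone and P. D. Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67, 1988.
\bibitem[BT96]{BT} V. Bally and D. Talay. The law of the Euler scheme for stochastic differential equations II. \emph{Monte Carlo Methods Appl.} 2, 1996.
\bibitem[CEHR18]{CEHR} N. Cuneo, J.-P. Eckmann, M. Hairer and L. Rey-Bellet. Non-equilibrium steady states for networks of oscillators. \emph{Electron. J. Probab.} 23, no.~55, 2018.
\bibitem[CGP26]{CGP} Z.-Q. Chen, M. Grothaus and O. Pfohl. Hypocoercivity for Hamiltonian diffusions with singular drift. arXiv:2607.02777, 2026.
\bibitem[DHHM22]{DHHM} H. Dietert, F. H\'erau, H. Hutridurga and C. Mouhot. Quantitative geometric control in linear kinetic theory. Preprint, 2022.
\bibitem[DNT26]{DNT} M. H. Duong, H. D. Nguyen and W. Tao. Ergodicity and asymptotic limits for Langevin interacting systems with singular forces and multiplicative noises. arXiv:2601.04974, 2026.
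\bibitem[EPR99a]{EPR1} J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. \emph{Comm. Math. Phys.} 201, 1999.
\bibitem[EPR99b]{EPR2} J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet. Entropy production in nonlinear, thermally driven Hamiltonian systems. \emph{J. Stat. Phys.} 95, 1999.
\bibitem[Fri67]{Fr} J. Frisch. Points de platitude d'un morphisme d'espaces analytiques complexes. \emph{Invent. Math.} 4, 1967.
\bibitem[GKI85]{GKI} S. Goldstein, C. Kipnis and N. Ianiro. Stationary states for a mechanical system with stochastic boundary conditions. \emph{J. Stat. Phys.} 41, 1985.
\bibitem[GLP81]{GLP} S. Goldstein, J. L. Lebowitz and E. Presutti. Mechanical system with stochastic boundaries. In \emph{Random Fields (Esztergom, 1979)}. North-Holland, 1981.
\bibitem[Hai05]{Hai} M. Hairer. A probabilistic argument for the controllability of conservative systems. Preprint, 2005.
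\bibitem[HM09]{HM09} M. Hairer and J. C. Mattingly. Slow energy dissipation in anharmonic oscillator chains. \emph{Comm. Pure Appl. Math.} 62, 2009.
\bibitem[HM19]{HeM} D. P. Herzog and J. C. Mattingly. Ergodicity and Lyapunov functions for Langevin dynamics with singular potentials. \emph{Comm. Pure Appl. Math.} 72, 2019.
\bibitem[KS85]{KS} S. Kusuoka and D. Stroock. Applications of the Malliavin calculus, Part II. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 32, 1985.
\bibitem[LM20]{LM} Y. Lu and J. C. Mattingly. Geometric ergodicity of Langevin dynamics with Coulomb interactions. \emph{Nonlinearity} 33, 2020.
\bibitem[MMP12]{MMP} J. C. Mattingly, S. A. McKinley and N. S. Pillai. Geometric ergodicity of a bead-spring pair with stochastic Stokes forcing. \emph{Stochastic Process. Appl.} 122, 2012.
\bibitem[MNV03]{MNV} C. Maes, K. Neto\v{c}n\'y and M. Verschuere. Heat conduction networks. \emph{J. Stat. Phys.} 111, 2003.
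\bibitem[PR00]{PR} K. Pich\'or and R. Rudnicki. Continuous Markov semigroups and stability of transport equations. \emph{J. Math. Anal. Appl.} 249, 2000.
\bibitem[RT02]{RT} L. Rey-Bellet and L. E. Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. \emph{Comm. Math. Phys.} 225, 2002.
\end{thebibliography}

\end{document}
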